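\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Subcritical SPDEs without pathwise uniqueness]{Failure of pathwise uniqueness for the stochastic heat equation with a subcritical drift}
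\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the stochastic heat equation with additive space-time white noise, drifts of H\"older--Besov regularity $\alpha>-3$ are subcritical. We prove that subcriticality does not imply pathwise uniqueness. For every $\alpha<-9/4$ we construct a time-independent drift, continuous in space with values in $\C^\alpha$, and two stationary solutions which have the same noise, the same initial condition and the same law, but separate immediately. Both are limits in law of smooth approximations, and no limit point of these approximations is a strong solution.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Brownian motion with a distributional drift}
The one-dimensional equation
\[
\dd X_t=b(X_t)\,\dd t+\dd B_t
\]
can be given a meaning for many distributions $b$. The best known case is $b=\beta\delta_0$, the skew Brownian motion, which is a strong solution when $|\beta|\le1$ \cite{HS}.

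Write $\C^\alpha=B^\alpha_{\infty,\infty}(\R)$. A drift in $\C^\alpha$ is negligible at small scales as soon as $\alpha>-1$, whereas pathwise uniqueness is known for $\alpha>-1/2$ \cite{BC}. The scale function explains this gap. It turns the equation into a driftless one with a $(1+\alpha)$-H\"older coefficient, and Barlow \cite{Bar} found nondegenerate coefficients of any exponent below $1/2$ for which there is no strong solution.

\subsection{The heat equation with a distributional drift}
We are concerned with the infinite-dimensional counterpart
\begin{equation}\label{eq:SPDE}
\left\{\begin{aligned}
&\partial_tu_t(x)=\tfrac12\partial^2_{xx}u_t(x)+b(x,u_t(x))+\dot W_t(x),\qquad t,x\in[0,1],\\
&u_t(0)=u_t(1)=0,
\end{aligned}\right.
\end{equation}
where $\dot W$ is a space-time white noise and $b(x,\cdot)\in\C^\alpha$ uniformly in $x$. Replacing $u$ by $\lambda^{-1/2}u_{\lambda^2t}(\lambda x)$ replaces $b$ by $\lambda^{3/2}b(\lambda x,\lambda^{1/2}\cdot)$, which multiplies the homogeneous $\C^\alpha$ norm by $\lambda^{(3+\alpha)/2}$. The equation is thus subcritical for $\alpha>-3$.

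Regularisation by noise for \eqref{eq:SPDE} goes back to Gy\"ongy and Pardoux \cite{GP}. Bounebache and Zambotti \cite{BZ} constructed the skew equation, $b=\kappa\delta_0$, by Dirichlet forms. For drifts which do not depend on $x$, Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} obtained strong existence and pathwise uniqueness when $\alpha>-1$ or $b$ is a finite measure. Butkovsky and Mytnik \cite{BM} obtained uniqueness in law when $\alpha>-3/2$.

Labb\'e, Le Guerch and Zambotti \cite{LLZ} recently showed that, at equilibrium, the skew equation converges to the reflected one as $\kappa\to+\infty$. They stress that a subcritical equation then becomes critical, and that the sewing methods of \cite{ABLM} do not reach the limit. This raises the question of how far pathwise well-posedness extends between the skew equation and criticality. To our knowledge, no obstruction was known in the subcritical range. For failures of strong solvability for critical SDEs in finite dimension, see \cite{LZ}.

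Let $p$ be the Dirichlet heat kernel on $[0,1]$, $P$ its semigroup, and $V_t(x)=\int_0^t\int_0^1p_{t-s}(x,y)W(\dd s,\dd y)$. We use the mild formulation of \cite{ABLM,LLZ}, with mollifications of $b$ in place of arbitrary approximating sequences.

\begin{definition}\label{def:sol}
A continuous adapted field $u$ is a \emph{solution} of \eqref{eq:SPDE} if $u_t=P_tu_0+K_t+V_t$, where $K$ has the following property. For every even Schwartz function $\varrho$ of integral $1$, with $\varrho_r=r\varrho(r\cdot)$,
\[
\sup_{t,x\in[0,1]}\Big|\int_0^t\!\!\int_0^1p_{t-s}(x,y)\,\big(\varrho_r*b(y,\cdot)\big)(u_s(y))\,\dd y\,\dd s-K_t(x)\Big|\underset{r\to\infty}{\longrightarrow}0
\]
in probability. A solution is \emph{strong} if it is a measurable function of $(u_0,W)$.
\end{definition}

\subsection{Main results}
Fix $\alpha<-9/4$. In Section~\ref{sec:static} we define an explicit drift
\[
b=\sum_kb_k\in C([0,1],\C^\alpha),
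\]
where each $b_k$ is smooth and bounded, and the series converges in $C([0,1],\C^\alpha)$. The truncation $b^N=\sum_{k\le N}b_k$ is one of the mollifications in Definition~\ref{def:sol}. Equation \eqref{eq:SPDE} with drift $b^N$ has a reversible probability measure $\mu_N$. We write $u^N$ for its solution started from a variable of law $\mu_N$ independent of $W$.

The first result says that the equation with drift $b$ can be solved, with no renormalisation.

\begin{theorem}\label{thm:exist}
The laws of $u^N$ are tight in $C([0,1]^2)$. If $(u,W)$ is a limit point in law of $(u^N,W)$, then $u$ is a stationary and reversible solution of \eqref{eq:SPDE}.
\end{theorem}

The second says that two different approximations never stay close. It concerns classical solutions only, so it does not depend on Definition~\ref{def:sol}.

\begin{theorem}\label{thm:sep}
For all $t_*,\delta\in(0,1)$ there exist $c_*>0$ and $N_*$ with the following property. Let $N'>N\ge N_*$, and let $u^N$ and $u^{N'}$ be driven by the same noise, with any coupling of their initial conditions that is independent of $W$. Then
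\[
\PP\Big(\sup_{t\le t_*,\,x\in[0,1]}|u^N_t(x)-u^{N'}_t(x)|\ge c_*\Big)\ge1-\delta .
\]
\end{theorem}

Together they give our main result.

\begin{theorem}\label{thm:main}
Let $Q$ be any limit point of the laws of $(u^N,W)$. On some filtered probability space there are two solutions $u,v$ of \eqref{eq:SPDE}, driven by the same white noise $W$, such that
\begin{enumerate}
\item $u_0=v_0$, and both $(u,W)$ and $(v,W)$ have law $Q$;
\item almost surely, for every $t>0$, $u$ and $v$ do not coincide on $[0,t]\times[0,1]$.
\end{enumerate}
In particular, neither solution is strong. Moreover, pathwise uniqueness fails for almost every deterministic initial condition, with respect to the law of $u_0$.
\end{theorem}

The regularities $\alpha\in(-3,-9/4)$ are subcritical, so scaling does not determine the threshold for strong well-posedness of \eqref{eq:SPDE}. No argument which uses only the norm of $b$ in $C([0,1],\C^\alpha)$ can give pathwise uniqueness below $-9/4$.

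\subsection{Additive versus multiplicative noise}
The exponent $-9/4$ has a simple heuristic origin. The field $\sin(nu)$ decorrelates over distances $n^{-2}$ and times $n^{-4}$. Hence the drift $n^{3-\gamma}\sin(nu)$, which has size one in $\C^{\gamma-3}$, acts on larger scales as a new white noise of strength $n^{-\gamma}$. Two solutions feel the same new noise only where their difference $w$ is much smaller than $1/n$. Summing over frequencies, $w$ should behave like a solution of
\begin{equation}\label{eq:MMP}
\partial_tw=\tfrac12\partial_{xx}^2w+|w|^\gamma\,\dot W',\qquad \gamma=\alpha+3 .
\end{equation}
Pathwise uniqueness holds for \eqref{eq:MMP} when $\gamma\ge3/4$, by Mytnik and Perkins \cite{MP} and Li, Xiong and Yang \cite{LXY}. For $\gamma<3/4$, Mueller, Mytnik and Perkins \cite{MMP} constructed a nonzero solution started from zero. Other recent results on irregular multiplicative noise are \cite{Han,SBM}.

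The work \cite{MMP} is the closest to ours. We take from it the mechanism behind non-uniqueness: among many small signed perturbations, one grows to a large size by a gambler's ruin. Their theorem cannot be applied here, because the difference of two solutions of \eqref{eq:SPDE} satisfies no closed equation. The conclusion also differs. Uniqueness in law fails for \eqref{eq:MMP}, whereas our two solutions have the same law.

\subsection{Proof strategy}
The drift is a sum of sine waves in $u$, carried by thin and well separated strips in $x$. As in \cite{LLZ}, working at equilibrium is essential. Under $\mu_N$ the phase of the wave on a strip is almost uniform, so the total force exerted by the strip has almost zero conditional mean. This allows us to replace the drift by an explicit martingale, in the spirit of Kipnis and Varadhan \cite{KV}, up to an error of second order. The appearance of a noise in place of a divergent term is reminiscent of \cite{Hai}.

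The error is estimated for each solution separately. This is precise enough only in regions containing no strip of low frequency, and we arrange the strips so that such regions abound at all scales.

We then argue by induction from small to large scales. In a space-time box where the two solutions are close, the martingale driving their difference must come back near zero. With a small but explicit probability it does not, and such events are independent for distinct boxes. When $\gamma<3/4$, a larger box contains enough small boxes for one of these events to occur.

\subsection{Possible extensions}
Three questions are not settled here. First, our drift depends on $x$, and the construction uses this to keep frequencies apart. We expect counterexamples which do not depend on $x$. Second, we do not prove that the limit point in Theorem~\ref{thm:exist} is unique. Third, \eqref{eq:MMP} suggests that $-9/4$ is optimal, but we prove only the negative half of this statement.

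\subsection{Outline of the paper}
Section~\ref{sec:static} defines the drift and studies $\mu_N$. Section~\ref{sec:mart} contains the martingale approximation and the proof of Theorem~\ref{thm:exist}. Theorems~\ref{thm:sep} and~\ref{thm:main} are proved in Section~\ref{sec:sep}.

We write $|\cdot|_q$ for $L^q$ norms in space, $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2$ in space, and $\|\cdot\|_p$ for $L^p$ norms of random variables. The heat kernel on $\R$ is $g_t$, and $d((t,x),(t',x'))=|t-t'|^{1/2}\vee|x-x'|$. The positive constants $c,C,C_p$ may depend on the parameters fixed in Subsection~\ref{sub:drift}, but never on $N$, $N'$ or the level $k$.

\section{The drift and the stationary measures}\label{sec:static}

\subsection{Construction of the drift}\label{sub:drift}
Choose $\eps\in(0,10^{-4}]$ with $\alpha<-9/4-2\eps$, and set
\[
\gamma=\tfrac34-2\eps,\qquad \eta=\eps/100 .
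\]
Choose an integer $D$ with $1.05\le(1+\eta)^D\le1.1$. Let
\[
n_k=\exp\big((1+\eta)^k\big),\qquad L_k=(\log n_k)^4,
\]
and let $\ell_k,h_k$ be the powers of $2$ such that
\[
n_k^{-1/2-2\eps}\le\ell_k<2n_k^{-1/2-2\eps},\qquad L_kn_k^{-2}\le h_k<2L_kn_k^{-2}.
\]
We only use indices $k\ge k_0$, where $k_0$ is so large that
\[
n_{k+1}\ge2n_k\ge100,\quad \ell_{k+1}\le\ell_k/8\le1/32,\quad h_{k+1}\le h_k/2,\quad 8h_k\le\ell_{k+2D}.
\]
Note that
\begin{equation}\label{eq:scales}
n_{k+1}=n_k^{1+\eta},\qquad n_{k-D}\ge n_k^{0.9},\qquad n_k^{-0.56}\le\ell_{k+D}\le2n_k^{-0.525}.
\end{equation}

Let $\mathcal P_k$ be the partition of $[1/4,1/2)$ into dyadic intervals of length $\ell_k$. We define \emph{cells} by induction on $k\ge k_0$. A cell of level $k$ is an interval $[2ih_k,(2i+1)h_k)$, $i\in\mathbb N$, which lies in the first quarter of an interval of $\mathcal P_{k+D}$ and meets no cell of lower level. Thus all cells are disjoint.

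A \emph{strip} of level $k$ is an interval $S$ of length $n_k^{-2}$ with the same centre $x_S$ as a cell of level $k$. We denote this cell by $I_S$. Fix a nonnegative $\vartheta\in C_c^\infty(-\frac12,\frac12)$ of integral $1$, and set
\begin{equation}\label{eq:b}
\vartheta_S(x)=\vartheta\big(n_k^2(x-x_S)\big),\qquad
b_k(x,y)=n_k^{3-\gamma}\sin(n_ky)\sum_{S\text{ of level }k}\vartheta_S(x).
\end{equation}
We have $\sup_x\|b_k(x,\cdot)\|_{\C^\alpha}\le Cn_k^{3-\gamma+\alpha}$, which is summable. Hence $b=\sum_kb_k$ belongs to $C([0,1],\C^\alpha)$. For an even Schwartz function $\varrho$,
\begin{equation}\label{eq:moll}
\varrho_r*b=\sum_k\hat\varrho(n_k/r)\,b_k .
\end{equation}
This equals $b^N$ if $r=n_N$ and $\hat\varrho$ is supported in $[-2,2]$ and equal to $1$ on $[-1,1]$.

For $k\ge k_0+D$, we call $J\in\mathcal P_k$ \emph{good} if it meets no cell of level smaller than $k-D$. Every cell which meets a good interval is contained in it.

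\begin{lemma}\label{lem:geom}
Each $\mathcal P_k$, $k\ge k_0+D$, contains a good interval. If $J\in\mathcal P_k$ is good, then
\begin{enumerate}
\item every interval of $\mathcal P_{k+1}$ contained in the middle quarter of $J$ is good;
\item every interval $J'\in\mathcal P_{k+D}$ contained in $J$ contains at least $2^{-D-3}\ell_{k+D}/h_k$ cells of level $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cells of level $k-D$ in $J$ lie in its first quarter, which gives (1). All intervals of $\mathcal P_{k_0+D}$ are good, so the existence claim follows by induction.

For (2), consider the dyadic intervals of length $h_k$ in the first quarter of $J'$ which have even index and which, for each $k-D\le j<k$, lie in a dyadic interval of length $h_j$ with odd index. They are cells of level $k$. These conditions prescribe $D+1$ distinct binary digits, and $8h_{k-D}\le\ell_{k+D}$. So they hold for a proportion $2^{-D-1}$ of the intervals in that quarter.
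\end{proof}

\subsection{Estimates under the stationary measures}
When a strip $S$ is given, we drop the level from the notation $n,L,h$. Set
\[
U_S(u)=2n^{2-\gamma}\!\int\vartheta_S(x)\cos(nu(x))\,\dd x,\qquad G_S(u)=\int_Sb(x,u(x))\,\dd x ,
\]
so that $|U_S|\le1$. Let $\mu_N$ be the probability measure whose density with respect to the Brownian bridge is proportional to $\exp(-\sum_SU_S)$, the sum being over strips of level at most $N$. Since $b^N$ is smooth and bounded, it is classical that $u^N$ is reversible for $\mu_N$, and that its Dirichlet form $\mathcal E$ is the closure of $\frac12\mu_N[|\nabla f|_2^2]$ on smooth cylinder functions; see \cite[Chapter 12]{DPZ}.

Let $\mathcal G_S$ be the $\sigma$-field generated by the path outside the interior of $I_S$. Given $\mathcal G_S$, the path on $I_S$ is a Brownian bridge tilted by $e^{-U_S}$.

We call a functional $F$ \emph{$S$-local} if it is bounded, depends only on the path in the middle half of $I_S$, and satisfies $F(u+2\pi/n)=F(u)$. Its phase average
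\[
\bar F(u)=\frac n{2\pi}\int_0^{2\pi/n}F(u+\phi)\,\dd\phi
\]
is invariant under the addition of constants. We say that $F$ is odd if $F(-u)=-F(u)$.

\begin{lemma}\label{lem:phase}
Let $\W$ be the law on $I_S$ of a Brownian motion with any starting point, or of a Brownian bridge with any endpoints. Let $\Delta_S$ be the increment of the path over $I_S$. For $F$ $S$-local and $\iota\in\{0,1\}$,
\[
\big|\W[\Delta_S^\iota(F-\bar F)]\big|\le Ce^{-L/16}\,\W[|\Delta_S|^\iota]\,\sup|F| .
\]
\end{lemma}

\begin{proof}
Let $\mathsf t$ vanish at the endpoints of $I_S$, equal $1$ on its middle half, and be affine in between. Then $|\mathsf t'|_2^2=8/h$. Under $\W$ we can write $u=\phi\,\mathsf t+u^\perp$, where $\phi\sim\mathcal N(0,h/8)$ is independent of $u^\perp$. Both $\Delta_S$ and $\bar F$ are functions of $u^\perp$, and $F(u)=F(u^\perp+\phi)$. Since $n^2h\ge L$, a Fourier expansion shows that the law of $\phi$ modulo $2\pi/n$ has density $1+O(e^{-L/16})$ with respect to the uniform law.
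\end{proof}

\begin{proposition}\label{prop:static}
The following bounds hold for $p\ge2$ and strips of level at most $N$.
\begin{enumerate}
\item $\mu_N[|u(x)-u(y)|^p]\le C_p|x-y|^{p/2}$. Hence $(\mu_N)$ is tight and $\mu_N[|u|_\infty^p]\le C_p$.
\item If each $F_S$ is $S$-local and odd, then $\|\sum_SF_S\|_{L^p(\mu_N)}\le C_p(\sum_S\sup|F_S|^2)^{1/2}$.
\item Consider $M$ strips and, for each, an event with $S$-local indicator whose probability is at least $\theta$ for a Brownian motion on $I_S$ with any starting point. The $\mu_N$-probability that fewer than $\theta M/16$ of these events occur is at most $Ce^{-c\theta M}$.
\item $|\mu_N[G_S\,|\,\mathcal G_S]|\le Cn^{-10}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z_S(y)$ be the expectation of $e^{-U_S}$ for a Brownian motion on $I_S$ started from $y$. Define a law $\nu$ on $C([0,1/2])$ by constructing the path from left to right, starting from $0$. Outside the cells of level at most $N$ it is a Brownian motion. Across such a cell $I_S$, entered at height $y_S$, it is a Brownian motion tilted by $e^{-U_S}/Z_S(y_S)$. This density lies in $[e^{-2},e^2]$.

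The phase average of $e^{-U_S}$ is even and invariant under the addition of constants. It is therefore orthogonal to $\Delta_S$ under the law of Brownian motion. Likewise, the phase average of $F_Se^{-U_S}$ has mean zero when $F_S$ is odd. By Lemma~\ref{lem:phase}, given the path to the left of $I_S$, the conditional means under $\nu$ of $\Delta_S$ and $F_S$ are bounded by
\[
Ce^{-L/16}h^{1/2}\le Ch\qquad\text{and}\qquad Ce^{-L/16}\sup|F_S| .
\]
There are at most $n_k^2$ strips of level $k$, so $\sum_Se^{-L/16}<\infty$.

Burkholder's inequality now gives (2) under $\nu$. It also gives the moment bound in (1) under $\nu$: we split $[x,y]$ into full cells, Brownian stretches and at most two parts of cells, and use the bound on the density for the latter. Under $\nu$, each event in (3) has conditional probability at least $e^{-2}\theta\ge\theta/8$ given the path to the left of its cell. So (3) holds under $\nu$ by comparison with a binomial variable.

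The restriction of $\mu_N$ to $[0,1/2]$ has a density with respect to $\nu$ proportional to $g_{1/2}(u(1/2))\prod_SZ_S(y_S)$. By Lemma~\ref{lem:phase}, $Z_S(y)/Z_S(0)=1+O(e^{-L/16})$. Also $\nu[g_{1/2}(u(1/2))]\ge c$, because $\nu[u(1/2)^2]\le C$. The density is therefore bounded uniformly in $N$. On $[1/2,1]$ the path is a Brownian bridge from $u(1/2)$ to $0$. This proves (1), (2) and (3).

Finally, $G_Se^{-U_S}=\frac12\partial_\phi e^{-U_S(u+\phi)}|_{\phi=0}$ has zero phase average and is bounded by $Cn$. Lemma~\ref{lem:phase} for the bridge gives (4).
\end{proof}

\section{Martingale approximation of the drift}\label{sec:mart}

\subsection{Correctors}
Fix a strip $S$. Let $\psi$ be a fixed smooth bump with values in $[0,1]$, rescaled so that it is supported in $[-h/8,h/8]$ and equals $1$ on $[-h/16,h/16]$. For $0<s\le\tau:=Ln^{-4}$ and $x\in S$, set
\[
\kappa_s=\frac{\psi g_s}{\int\psi g_s},\qquad \kappa_s^x=\kappa_s(\cdot-x),\qquad
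\omega(s)=\exp\Big(-\frac{n^2}2\int_0^s|\kappa_r|_2^2\,\dd r\Big).
\]
Then $\kappa^x_s$ is a probability density supported in the middle half of $I_S$. Since $h^2/s\ge L$, Gaussian tail bounds give
\begin{equation}\label{eq:kappa}
\begin{gathered}
cs^{-1/2}\le|\kappa_s|_2^2\le Cs^{-1/2},\qquad e^{-Cn^2\sqrt s}\le\omega(s)\le e^{-cn^2\sqrt s},\\
|\partial_s\kappa_s-\tfrac12\kappa_s''|_1\le Cn^4e^{-cL}.
\end{gathered}
\end{equation}
Define
\begin{align*}
\Gamma_x(u)&=n^4\int_0^\tau\omega(s)\,e^{in\langle u,\kappa_s^x\rangle}\,\dd s,
\qquad\quad \chi_x(u)=n^{-1-\gamma}\vartheta_S(x)\Im\Gamma_x(u),\\
\Theta_x(u)&=\nabla\chi_x(u)=n^{4-\gamma}\vartheta_S(x)\int_0^\tau\omega(s)\cos(n\langle u,\kappa^x_s\rangle)\,\kappa_s^x\,\dd s,\\
R_x(u)&=\int_Sb(y,u(y))\,\Theta_x(u)(y)\,\dd y .
\end{align*}
The function $\Theta_x(u)$ is supported in $I_S$. The functional $R_x$ is $S$-local and odd. From \eqref{eq:kappa},
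\begin{equation}\label{eq:bounds}
\begin{gathered}
|\Gamma_x|\le C,\qquad |\Theta_x|_1\le Cn^{-\gamma},\qquad|\Theta_x|_2\le Cn^{1-\gamma},\qquad|R_x|\le Cn^{3-2\gamma},\\
|\Gamma_x(u)-\Gamma_x(v)|+n^{\gamma-1}|\Theta_x(u)-\Theta_x(v)|_2\le Cn\sup_{I_S}|u-v| .
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:ito}
Let $S$ have level at most $N$, and let $u=u^N$. There are functionals $E_x$ with $|E_x(u)|\le Cn^{-10}(1+|u|_\infty)$ such that, for $x\in S$,
\begin{equation}\label{eq:ito}
b(x,u_t(x))\,\dd t=-\dd\chi_x(u_t)+\langle\Theta_x(u_t),\dd W_t\rangle+(R_x+E_x)(u_t)\,\dd t .
\end{equation}
Moreover $R_S=\int_SR_x\,\dd x$ satisfies $\|\mu_N[R_S\,|\,\mathcal G_S]\|_{L^p(\mu_N)}\le C_pn^{-10}$.
\end{lemma}

\begin{proof}
Let $f_s(u)=\omega(s)\sin(n\langle u,\kappa_s^x\rangle)$ and $e_s=\partial_s\kappa^x_s-\frac12(\kappa^x_s)''$. The only strip meeting $I_S$ is $S$. By It\^o's formula, the drift of $f_s(u_t)$ is $\mathcal Lf_s(u_t)$, where
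\[
\mathcal Lf_s(u)=\partial_sf_s(u)+n\omega(s)\cos(n\langle u,\kappa_s^x\rangle)\Big(\int_Sb(y,u(y))\kappa_s^x(y)\,\dd y-\langle u,e_s\rangle\Big).
\]
Multiply by $n^{3-\gamma}\vartheta_S(x)$, integrate over $s\in[s_0,\tau]$, and let $s_0\downarrow0$. Since $f_{s_0}(u)\to\sin(nu(x))$, we obtain \eqref{eq:ito} with
\[
E_x(u)=n^{3-\gamma}\vartheta_S(x)\Big(f_\tau(u)-n\int_0^\tau\omega(s)\cos(n\langle u,\kappa_s^x\rangle)\langle u,e_s\rangle\,\dd s\Big).
\]
The bound on $E_x$ follows from \eqref{eq:kappa} and $L=(\log n)^4$.

The function $\kappa_s^x$ is smooth and supported inside $I_S$. Gaussian integration by parts for the tilted bridge on $I_S$ therefore gives $\mu_N[\mathcal Lf_s\,|\,\mathcal G_S]=0$. Integrating in $s$ as above, and then in $x$, shows that $R_S+\int_SE_x\,\dd x-G_S$ has zero conditional mean. We conclude by Proposition~\ref{prop:static}(1) and (4).
\end{proof}

\subsection{Key proposition and proof of Theorem~\ref{thm:exist}}
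Let $A$ be a union of strips of the same level $j\le N$, and let $0\le t_0<t_1\le1$. For a deterministic function $\Phi$ on $[t_0,t_1]\times[0,1]$, set
\begin{align*}
\mathcal M_A(\Phi)&=\int_{t_0}^{t_1}\Big\langle\int_A\Phi_t(x)\,\Theta_x(u^N_t)\,\dd x,\ \dd W_t\Big\rangle,\\
\tn\Phi&=\sup_t|\Phi_t|_1+\|\Phi\|_{L^2}+\int_{t_0}^{t_1}\big(|\partial_t\Phi_t|_1+|\partial_x\Phi_t|_2\big)\,\dd t ,
\end{align*}
where $\|\Phi\|_{L^2}$ is the space-time norm. Cells are disjoint, so by \eqref{eq:bounds} and the Cauchy--Schwarz inequality, the quadratic variation of $\mathcal M_A(\Phi)$ is at most $Cn_j^{-2\gamma}\|\Phi\|_{L^2}^2$.

\begin{proposition}\label{prop:approx}
For $\Phi$ of class $C^1$ and $p\ge2$,
\[
\Big\|\int_{t_0}^{t_1}\!\!\int_A\Phi_t(x)\,b(x,u^N_t(x))\,\dd x\,\dd t-\mathcal M_A(\Phi)\Big\|_p\le C_p\,n_j^{-1.45}\,\tn\Phi .
\]
\end{proposition}

The proof is given in the next subsection. We first apply the estimate to heat kernels. Let $\mathsf p_r(x,y)$ be either $p_r(x,y)$ or $g_r(x-y)$. For $z=(t,x)\in[t_0,1]\times[0,1]$, set $\mathsf p^z(s,y)=\mathsf p_{t-s}(x,y)\one_{s<t}$ and
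\[
K_A(z)=\int_{t_0}^1\!\int_A\mathsf p^z(s,y)\,b(y,u^N_s(y))\,\dd y\,\dd s .
\]

\begin{corollary}\label{cor:heat}
We have $|K_A(z)-K_A(z')|\le Cn_j^3\,d(z,z')$, and
\[
\|K_A(z)-\mathcal M_A(\mathsf p^z)\|_p\le C_pn_j^{-1.4},\qquad\big\|\sup_z|K_A(z)|\big\|_p\le C_pn_j^{-0.7}.
\]
\end{corollary}

\begin{proof}
The first bound holds because $|b_j|\le Cn_j^3$. For $r\le1$, both kernels satisfy
\[
|\mathsf p_r|_1\le1,\quad|\partial_r\mathsf p_r|_1\le Cr^{-1},\quad|\mathsf p_r|_2\le Cr^{-1/4},\quad|\partial_y\mathsf p_r|_2\le Cr^{-3/4}.
\]
On the time interval $[t_0,t-n_j^{-6}]$ we thus have $\tn{\mathsf p^z}\le C\log n_j$, and Proposition~\ref{prop:approx} applies. The remaining time contributes at most $Cn_j^{-3}$ to $K_A(z)$, and at most $C_pn_j^{-\gamma-3/2}$ to $\|\mathcal M_A(\mathsf p^z)\|_p$. This proves the second bound.

It follows that $\|K_A(z)\|_p\le C_pn_j^{-\gamma}$. The third bound is obtained by taking the maximum over a grid of $d$-mesh $n_j^{-4}$, with $p$ large, and using the first bound.
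\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $K_j[u](t,x)=\int_0^t\int_0^1p_{t-s}(x,y)b_j(y,u_s(y))\,\dd y\,\dd s$. Then
\[
u^N_t=P_tu^N_0+V_t+\sum_{j\le N}K_j[u^N](t,\cdot).
\]
The first term is tight by Proposition~\ref{prop:static}(1), and the law of $V$ is fixed. By Corollary~\ref{cor:heat}, each $K_j[u^N]$ lies in a compact set which does not depend on $N$, and $\E\sup|K_j[u^N]|\le Cn_j^{-0.7}$. Tightness follows.

We regard $W$ as a Brownian sheet. Let $(u,W)$ be a limit point. The map $u\mapsto K_j[u]$ is continuous, so the last bound passes to the limit, and
\[
u_t=P_tu_0+V_t+\sum_jK_j[u](t,\cdot),\qquad\sum_j\sup|K_j[u]|<\infty\quad\text{a.s.}
\]
By \eqref{eq:moll} and dominated convergence in $j$, the convergence required in Definition~\ref{def:sol} holds on this event for every $\varrho$. Stationarity, reversibility, and the independence of the future increments of $W$ from the past of $(u,W)$ are preserved under convergence in law.
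\end{proof}

\subsection{Proof of Proposition~\ref{prop:approx}}
Write $n=n_j$ and $u=u^N$. Multiply \eqref{eq:ito} by $\Phi_t(x)$ and integrate over $[t_0,t_1]\times A$. After an integration by parts in time, the term with $\chi_x$ is bounded by $Cn^{-1-\gamma}\tn\Phi$. The term with $E_x$ has $L^p$ norm at most $C_pn^{-10}\tn\Phi$.

It remains to treat $R_x$. Let $\Phi_S(t)$ be the mean of $\Phi_t$ over $S$, and let $\tilde R_S=R_S-\mu_N[R_S\,|\,\mathcal G_S]$. Then
\begin{equation}\label{eq:three}
\int_S\Phi_t(x)R_x\,\dd x=\Phi_S(t)\,\mu_N[R_S\,|\,\mathcal G_S]+\int_S\big(\Phi_t(x)-\Phi_S(t)\big)R_x\,\dd x+\Phi_S(t)\tilde R_S .
\end{equation}
We sum over $S\subset A$ and integrate in time.

\smallskip\noindent\emph{First term.} We have $\sum_S|\Phi_S(t)|\le n^2|\Phi_t|_1$. By Lemma~\ref{lem:ito}, the contribution has $L^p$ norm at most $C_pn^{-8}\tn\Phi$.

\smallskip\noindent\emph{Second term.} For fixed $t$, this is an odd $S$-local functional. By \eqref{eq:bounds} it is bounded by
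\[
Cn^{3-2\gamma}|S|^{3/2}\,|\one_S\partial_x\Phi_t|_2=Cn^{-2\gamma}|\one_S\partial_x\Phi_t|_2 .
\]
By stationarity, Proposition~\ref{prop:static}(2) and Minkowski's inequality in time, the contribution has $L^p$ norm at most $C_pn^{-2\gamma}\tn\Phi$.

\smallskip\noindent\emph{Third term.} We use the Feynman--Kac bound familiar from particle systems \cite[Appendix 1, Section 7]{KL}. For bounded $F(t,u)$, continuous in $t$ uniformly in $u$,
\begin{equation}\label{eq:FK}
\log\E\exp\int_{t_0}^{t_1}F(t,u_t)\,\dd t\le\int_{t_0}^{t_1}\sup_{\mu_N[f^2]=1}\big\{\mu_N[F(t,\cdot)f^2]-\mathcal E(f)\big\}\,\dd t .
\end{equation}
If $F$ is piecewise constant in time, this is the spectral bound on the self-adjoint Feynman--Kac semigroups. The general case follows by uniform approximation.

The Brownian bridge on $I_S$ satisfies the Poincar\'e inequality in $L^2(I_S)$ with constant $h^2/\pi^2$. Since $|U_S|\le1$, for cylinder functions $f$ we get
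\[
\operatorname{Var}_{\mu_N}(f\,|\,\mathcal G_S)\le Ch^2\mu_N\big[|\one_{I_S}\nabla f|_2^2\,\big|\,\mathcal G_S\big].
\]
Let $f_S=\mu_N[f\,|\,\mathcal G_S]$ and assume $\mu_N[f^2]=1$. As $\tilde R_S$ is conditionally centred and bounded by $Cn^{1-2\gamma}$,
\[
|\mu_N[\tilde R_Sf^2]|=|\mu_N[\tilde R_S(f-f_S)(f+f_S)]|\le Cn^{1-2\gamma}h\,\mu_N\big[|\one_{I_S}\nabla f|_2^2\big]^{1/2}.
\]
Cells are disjoint, so Young's inequality gives, for $\theta\in\R$,
\[
\theta\sum_S\Phi_S(t)\mu_N[\tilde R_Sf^2]-\mathcal E(f)\le C\theta^2n^{2-4\gamma}h^2\sum_S\Phi_S(t)^2\le C\theta^2L^2n^{-4\gamma}|\Phi_t|_2^2 .
\]
By \eqref{eq:FK}, the contribution of the third term is sub-Gaussian, with $L^p$ norm at most $C_pLn^{-2\gamma}\|\Phi\|_{L^2}$. Since $2\gamma>1.49$, the proposition follows.\qed

\section{Proof of Theorems~\ref{thm:sep} and~\ref{thm:main}}\label{sec:sep}

Fix $N'>N$ and a coupling as in Theorem~\ref{thm:sep}. Write $u=u^N$, $v=u^{N'}$ and $w=u-v$. The estimates of Section~\ref{sec:mart} apply to $u$ and to $v$ separately. The noise cancels in the difference, so in the weak sense
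\begin{equation}\label{eq:w}
\partial_tw=\tfrac12\partial_{xx}^2w+b^N(x,u)-b^{N'}(x,v).
\end{equation}

An event depending on $k$ holds \emph{with overwhelming probability} (w.o.p.) if, for every $p$, its complement has probability at most $C_pn_k^{-p}$, uniformly in $N$, $N'$ and the coupling. This property is stable under intersections of polynomially many (in $n_k$) events. A bound $\|X\|_p\le C_pa$ for all $p$ implies $|X|\le n_k^\theta a$ w.o.p., for any fixed $\theta>0$. When proving such statements we may and do assume that $k$ is large.

\subsection{Key propositions and proof of the theorems}
For $x$ in a strip $S$ of level $j$, set
\[
\Xi_x(t)=\one_{j\le N}\,\Theta_x(u_t)-\one_{j\le N'}\,\Theta_x(v_t),\qquad\Xi_S(t)=\int_S\Xi_x(t)\,\dd x .
\]
Suppose that $|w_t|\le\lambda$ on $I_S$, with $\lambda\ge1/n_{N+1}$. Then \eqref{eq:bounds} gives $|\Xi_x(t)|_2\le Cn_j\lambda^\gamma$. Indeed, for $j\le N$ we use $1\wedge n_j\lambda\le(n_j\lambda)^\gamma$, and for $j>N$ we use $n_j^{-\gamma}\le\lambda^\gamma$. Consequently, for any function $\varphi$,
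\begin{equation}\label{eq:upper}
\Big|\int_S\varphi(x)\,\Xi_x(t)\,\dd x\Big|_2^2\le C\lambda^{2\gamma}\int_S\varphi^2 .
\end{equation}

A \emph{box} of generation $k\ge k_0+D$ is a set $B=[s,s+\ell_k^2]\times J\subset[0,1]^2$, where $s\in\ell_k^2\{0,1,2,\dots\}$ and $J\in\mathcal P_k$ is good. Let $J^{\rm in}$ and $J^{\rm c}$ be the middle half and the middle quarter of $J$, and set
\[
B^{\rm in}=[s+\tfrac14\ell_k^2,\,s+\ell_k^2]\times J^{\rm in},\qquad B^{\rm c}=[s+\tfrac38\ell_k^2,\,s+\tfrac12\ell_k^2]\times J^{\rm c}.
\]
The \emph{children} of $B$ are the boxes of generation $k+1$ contained in $B^{\rm c}$. By Lemma~\ref{lem:geom}, there are $\frac1{32}(\ell_k/\ell_{k+1})^3$ of them. Define
\[
Q(B)=\sum_{S\subset J}\int_s^{s+\ell_k^2}|\Xi_S(t)|_2^2\,\dd t,\qquad m_k=n_k^{-3/2-5\eps},\qquad\lambda_k=n_k^{-1-\eta}.
\]
We say that $B$ is \emph{active} if $Q(B)\ge m_k^2$ or $\sup_B|w|\ge\lambda_k$.

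The strips of level $N+1$ act on $v$ only, and this starts the induction.

\begin{proposition}\label{prop:base}
For $k=N+1$, w.o.p.\ all boxes of generation $k$ are active.
\end{proposition}

\begin{proposition}\label{prop:step}
Let $k_0+D\le k\le N$. On an extension of the probability space there are independent events $E_B$, indexed by the boxes of generation $k$, such that $\PP(E_B)\ge c\,m_{k+1}/m_k$ and the following holds w.o.p. Every box $B$ of generation $k$ which has an active child, and for which $E_B$ occurs, is active.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Let $\mathcal A_k$ be the event that every box of generation $k$ has an active child. By Proposition~\ref{prop:base}, $\PP(\mathcal A_N^c)\le C/n_N$.

Let $k_0+D<k\le N$. A box of generation $k-1$ has at least $c\,n_{k-1}^{\eta(3/2+6\eps)}$ children $B$. For each of them,
\[
\PP(E_B)\ge c\,n_{k-1}^{-\eta(1+\eta)(3/2+5\eps)}.
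\]
The product of these two quantities is at least $c\,n_{k-1}^{\eta\eps/2}$. By independence, w.o.p.\ every box of generation $k-1$ has a child $B$ for which $E_B$ occurs. Proposition~\ref{prop:step} then gives $\PP(\mathcal A_k\setminus\mathcal A_{k-1})\le C/n_k$. Summing over generations, we obtain $\PP(\mathcal A_k^c)\le C/n_k$ for all $k_0+D\le k\le N$.

Fix $k$ such that $\ell_k^2\le t_*$ and $C/n_k\le\delta$. On $\mathcal A_k$ there is an active box $B'$ of generation $k+1$ in $[0,t_*]\times[0,1]$. Let $\lambda=\sup_{B'}|w|$. By \eqref{eq:upper}, either $\lambda\ge\lambda_{k+1}$ or
\[
m_{k+1}^2\le Q(B')\le C\,(\lambda\vee n_{N+1}^{-1})^{2\gamma}.
\]
For $N$ large enough, both cases give $\lambda\ge c_*$, with $c_*>0$ depending only on $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N_i\uparrow\infty$ be such that $(u^{N_i},W)$ converges in law to $Q$. By Skorokhod's theorem, we can choose initial conditions $u_0^{N_i}$ which converge almost surely and are independent of $W$. As in the criterion of Gy\"ongy and Krylov \cite{GK}, we consider two approximations at once. The triples $(u^{N_i},u^{N_{i+1}},W)$ are tight; let $(u,v,W)$ be a limit point.

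Property (1) holds by construction. The future increments of $W$ are independent of the past of $(u,v,W)$, since this is true along the sequence. By Theorem~\ref{thm:exist}, $u$ and $v$ are solutions in this joint filtration.

The event in Theorem~\ref{thm:sep} is closed, so its lower bound passes to the limit. As $\delta$ is arbitrary, $u$ and $v$ almost surely differ on $[0,t_*]\times[0,1]$. Letting $t_*\downarrow0$ along a sequence proves (2).

If $u=F(u_0,W)$ almost surely, then (1) gives $v=F(u_0,W)=u$, which contradicts (2). The same applies to $v$. Finally, condition on $u_0$. For almost every value of $u_0$, the field $W$ remains a white noise in the joint filtration. Property (2) and the almost sure identities in the proof of Theorem~\ref{thm:exist} also remain true. This gives the last assertion.
\end{proof}

It remains to prove the two propositions. From now on $n=n_k$, $L=L_k$, $h=h_k$, $\ell=\ell_k$ and $\rho=\ell_{k+D}$. By \eqref{eq:scales}, every strip in a box of generation $k$ has frequency at least $n^{0.9}$.

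\subsection{Regularity of the difference}

\begin{lemma}\label{lem:reg}
Let $k\le N$. W.o.p., every box $B$ of generation $k$ with $\sup_B|w|\le1/n$ satisfies
\[
|w(z)-w(z')|\le n^{-\gamma+\eta}\big(d(z,z')\vee\rho\big)^{1/2}\qquad\text{for all }z,z'\in B^{\rm in}.
\]
\end{lemma}

\begin{proof}
It suffices to treat one box $B=[s,s+\ell^2]\times J$. For $z=(t,x)\in B$, let
\[
Y(z)=\int_s^t\!\!\int_Jg_{t-r}(x-y)\big(b^N(y,u_r(y))-b^{N'}(y,v_r(y))\big)\,\dd y\,\dd r .
\]
Write $Y=Y'+Y''$, where $Y'$ collects the levels $j$ with $n_j\le n^2$. We apply Corollary~\ref{cor:heat} to $u$ and $v$, level by level. It shows that $Y'$ is $Cn^6$-Lipschitz for $d$, and that $\sup_B|Y''|\le n^{-1.2}$ w.o.p. It also shows that, w.o.p., at all points $z$ of a grid of $d$-mesh $n^{-8}$ in $B$,
\[
|Y'(z)-\mathcal N(g^z)|\le n^{-1.2},\qquad
\mathcal N(\Phi):=\int_s^{s+\ell^2}\Big\langle\sum_S\int_S\Phi_t(x)\Xi_x(t)\,\dd x,\ \dd W_t\Big\rangle .
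\]
Here the sum is over the strips in $J$ of frequency at most $n^2$, and $g^z$ is $\mathsf p^z$ for the kernel on $\R$.

On the event $\sup_B|w|\le1/n$, the quadratic variation of $\mathcal N(\Phi)$ is at most $Cn^{-2\gamma}\|\Phi\|_{L^2}^2$, by \eqref{eq:upper}. On the time interval of $B$ we have the standard bounds $\|g^z\|_{L^2}^2\le C\ell$ and $\|g^z-g^{z'}\|_{L^2}^2\le Cd(z,z')$. A continuous martingale $M$ started from $0$ satisfies
\[
\PP(|M_1|\ge x,\ \langle M\rangle_1\le a)\le2e^{-x^2/2a}.
\]
We apply this to all grid points and all pairs of grid points. By \eqref{eq:scales}, $n^{-1.2}\le n^{-\gamma}\rho^{1/2}$. Hence, w.o.p., the bound $\sup_B|w|\le1/n$ implies that for all $z,z'\in B$,
\[
|Y(z)|\le Cn^{-\gamma+\eta/2}\ell^{1/2},\qquad|Y(z)-Y(z')|\le Cn^{-\gamma+\eta/2}\big(d(z,z')\vee\rho\big)^{1/2}.
\]

By \eqref{eq:w}, the function $H=w-Y$ solves the heat equation in the interior of $B$. Since $1/n\le n^{-\gamma}\ell^{1/2}$, it is bounded on $B$ by $Cn^{-\gamma+\eta/2}\ell^{1/2}$. Interior derivative estimates give, on $B^{\rm in}$,
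\[
|H(z)-H(z')|\le Cn^{-\gamma+\eta/2}\ell^{-1/2}d(z,z')\le Cn^{-\gamma+\eta/2}d(z,z')^{1/2}.
\]
Adding the bounds on $Y$ and $H$ proves the lemma.
\end{proof}

\subsection{Lower bounds on the quadratic variation}
For a strip $S$ of level $k$, set $\Gamma_S=n^2\int\vartheta_S(x)\Gamma_x\,\dd x$. This functional is $S$-local and bounded by $C$, and $\Gamma_S(u+\phi)=e^{in\phi}\Gamma_S(u)$ for constants $\phi$. Moreover
\[
\int_S\!\int_{I_S}\Theta_x(u)(y)\,\dd y\,\dd x=n^{-2-\gamma}\Re\Gamma_S(u).
\]
The Cauchy--Schwarz inequality on $I_S$ therefore yields
\begin{equation}\label{eq:CS}
|\Xi_S(t)|_2^2\ge h^{-1}n^{-4-2\gamma}\big(\one_{k\le N}\Re\Gamma_S(u_t)-\one_{k\le N'}\Re\Gamma_S(v_t)\big)^2 .
\end{equation}
Given $c_0>0$, we call $S$ \emph{open} for a path if $|\Re\Gamma_S|\ge c_0$ and $|\Im\Gamma_S|\ge c_0$ on this path.

\begin{lemma}\label{lem:open}
There is $c_0>0$ such that, for $k\le N$, the following holds w.o.p. For all times $t$ outside a set of measure at most $n^{-10}$, every $J'\in\mathcal P_{k+D}$ contained in a good interval of $\mathcal P_k$ contains at least $c\rho/h$ strips of level $k$ which are open for $u_t$. The same holds for $v$ if $k\le N'$.
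\end{lemma}

\begin{proof}
Let $\W$ be the law of a Brownian motion on $I_S$. For $x\in S$, the variable $\langle u,\kappa_s^x\rangle-u(x_S)$ is centred Gaussian, with variance at most $C(\sqrt s+n^{-2})$. Its characteristic function is positive. Keeping only $s\le n^{-4}$ in the definition of $\Gamma_x$, and using \eqref{eq:kappa}, we get
\[
\W[|\Gamma_S|]\ge\W[\Gamma_S\,e^{-inu(x_S)}]\ge c .
\]
As $\Gamma_S$ is bounded, $\W(|\Gamma_S|\ge4c_0)\ge c$ for some $c_0>0$. When $|\Gamma_S(u)|\ge4c_0$, the strip is open for $u+\phi$ for at least half of the phases $\phi$. By Lemma~\ref{lem:phase}, $S$ is open with $\W$-probability at least $c$, whatever the starting point.

By Lemma~\ref{lem:geom}(2), each $J'$ contains at least $c\rho/h\ge n$ strips of level $k$. Proposition~\ref{prop:static}(3) and stationarity show that the claim holds w.o.p.\ at each fixed time. We conclude by Fubini's theorem and Markov's inequality.
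\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Here $k=N+1\le N'$. By \eqref{eq:CS} and Lemma~\ref{lem:open} for $v$, w.o.p.\ every box of generation $k$ satisfies
\[
Q(B)\ge c\,\ell^2\cdot\frac\ell h\cdot h^{-1}n^{-4-2\gamma}\ge cL^{-2}n^{-3-2\eps}\ge m_k^2 .\qedhere
\]
\end{proof}

For $k\le N$, the strips of level $k$ measure the size of $w$.

\begin{lemma}\label{lem:detect}
Let $k\le N$. W.o.p., every box $B$ of generation $k$ which is not active satisfies
\[
\iint_{B^{\rm in}}\big(|w|-n^{-1.01}\big)_+^2\le n^{-7/2-14\eps+\eta}.
\]
\end{lemma}

\begin{proof}
We work on the events of Lemmas~\ref{lem:reg} and~\ref{lem:open}. Let $(t,x)\in B^{\rm in}$, where $t$ is not one of the exceptional times of Lemma~\ref{lem:open}. Let $J'\in\mathcal P_{k+D}$ contain $x$, and set $\bar w=w_t(x)$. By Lemma~\ref{lem:reg} and \eqref{eq:scales}, $|w_t-\bar w|\le Cn^{-1.012}$ on $J'$.

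For a strip $S\subset J'$ of level $k$, \eqref{eq:bounds} gives
\[
\Gamma_S(v_t)=e^{-in\bar w}\,\Gamma_S(u_t)+O(n^{-0.012}).
\]
Since $B$ is not active, $n|\bar w|\le n^{-\eta}$. If $S$ is open for $u_t$, it follows that
\[
|\Re\Gamma_S(u_t)-\Re\Gamma_S(v_t)|\ge c_0n|\bar w|-C(n\bar w)^2-Cn^{-0.012}\ge\tfrac12c_0n\big(|\bar w|-n^{-1.01}\big).
\]
Summing \eqref{eq:CS} over the open strips in $J'$, we find
\[
\sum_{S\subset J'}|\Xi_S(t)|_2^2\ge c\rho L^{-2}n^{2-2\gamma}\big(|w_t(x)|-n^{-1.01}\big)_+^2 .
\]
We average over $x\in J'$, sum over $J'\subset J^{\rm in}$ and integrate in time. The exceptional times contribute at most $n^{-10}$ to the integral in the statement. This integral is therefore at most
\[
CL^2n^{2\gamma-2}Q(B)+n^{-10}.
\]
The lemma follows, since $2\gamma-2=-\frac12-4\eps$ and $Q(B)<n^{-3-10\eps}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}
Let $B=[s,s+\ell^2]\times J$ be a box of generation $k$, and set $s_1=s+\ell^2/4$. Choose a smooth function $\varphi$ with values in $[0,1]$, supported in $J^{\rm in}$, equal to $1$ on $J^{\rm c}$, and such that $|\varphi'|\le C\ell^{-1}$ and $|\varphi''|\le C\ell^{-2}$. For $t\in[s_1,s+\ell^2]$, define
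\[
X^B=\langle w_{s_1},\varphi\rangle,\qquad M^B_t=\sum_{S\subset J}\varphi(x_S)\int_{s_1}^t\langle\Xi_S(r),\dd W_r\rangle ,
\]
and extend $M^B$ as a constant before and after this interval. Cells are disjoint, so
\begin{equation}\label{eq:QV}
Q(B')\le\langle M^B\rangle_t\le Q(B)\qquad\text{for every child $B'$ of $B$ and all $t\ge s+\ell^2/2$.}
\end{equation}

\smallskip\noindent\emph{The events $E_B$.} Let $\sigma_B\in\{-1,1\}$ be the sign of $X^B$, with $\sigma_B=1$ if $X^B=0$. It is known at time $s_1$, so $\sigma_BM^B$ is a continuous martingale. Distinct boxes of generation $k$ use the noise on sets with disjoint interiors, so these martingales are pairwise orthogonal. By Knight's theorem \cite[Chapter V, Theorems 1.9 and 1.10]{RY}, on an extension of the probability space there are independent Brownian motions $\beta^B$ such that $\sigma_BM^B_t=\beta^B(\langle M^B\rangle_t)$. Set
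\[
E_B=\big\{\beta^B(\theta)>m_{k+1}\ \text{ for all }\theta\in[m_{k+1}^2,m_k^2]\big\}.
\]
These events are independent. The event $E_B$ occurs if $\beta^B(m_{k+1}^2)\ge2m_{k+1}$ and, during the following time $m_k^2$, the increment of $\beta^B$ stays above $-m_{k+1}$. By the reflection principle, $\PP(E_B)\ge c\,m_{k+1}/m_k$.

\smallskip\noindent\emph{The equation in the box.} Testing \eqref{eq:w} against $\varphi$, we can write
\begin{equation}\label{eq:box}
X^B+M^B_t=\langle w_t,\varphi\rangle-\frac12\int_{s_1}^t\langle w_r,\varphi''\rangle\,\dd r+\mathcal R^B_t .
\end{equation}
The remainder $\mathcal R_t^B$ has two parts. The first is the sum of the errors in Proposition~\ref{prop:approx}, for $u$ and $v$ and all levels present in $J$. Since $\tn\varphi\le C\ell$, its $L^p$ norm is at most $C_pn^{-1.3}\ell$.

The second is the martingale created by replacing $\varphi(x)$ with $\varphi(x_S)$ on each strip. On a strip of level $j$ we have $|\varphi-\varphi(x_S)|\le Cn_j^{-2}/\ell$. By \eqref{eq:bounds}, the quadratic variation of this martingale is at most $C\max_{j\ge k-D}n_j^{-4-2\gamma}\le Cn^{-4}$.

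Thus $\|\mathcal R_t^B\|_p\le C_pn^{-1.8}$ for every $t$. By Minkowski's inequality, w.o.p.
\begin{equation}\label{eq:rem}
\ell^{-2}\int_{s_1}^{s+\ell^2}|\mathcal R^B_t|\,\dd t\le n^{-1.7}\qquad\text{for all boxes $B$ of generation $k$.}
\end{equation}

We now work on the event where \eqref{eq:rem} and the conclusions of Lemmas~\ref{lem:reg} and~\ref{lem:detect} hold. We assume that $B$ is not active and has an active child $B'$, and we show that $E_B$ does not occur.

\smallskip\noindent\emph{The child satisfies $Q(B')\ge m_{k+1}^2$.} Otherwise, there is a point $z\in B^{\rm c}$ with $|w(z)|\ge\lambda_{k+1}\ge n^{-1-3\eta}$. Let $r=\frac14n^{-1/2-4\eps-8\eta}$, so that $\rho\le r\le\ell/8$. The $d$-ball of radius $r$ around $z$ lies in $B^{\rm in}$. By Lemma~\ref{lem:reg}, $|w|\ge\frac12n^{-1-3\eta}$ on this ball. Hence
\[
\iint_{B^{\rm in}}\big(|w|-n^{-1.01}\big)_+^2\ge c\,n^{-2-6\eta}r^3\ge c\,n^{-7/2-12\eps-30\eta}.
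\]
Since $31\eta<2\eps$, this contradicts Lemma~\ref{lem:detect}.

\smallskip\noindent\emph{The martingale returns near $-X^B$.} By Lemma~\ref{lem:detect} and the Cauchy--Schwarz inequality,
\[
\ell^{-2}\iint_{B^{\rm in}}|w|\le\ell\,n^{-1.01}+\ell^{-1/2}n^{-7/4-7\eps+\eta/2}\le Cn^{-3/2-6\eps+\eta/2}.
\]
Average the absolute value of \eqref{eq:box} over $t\in[s+\ell^2/2,s+\ell^2]$ and use \eqref{eq:rem}. We find a time $t$ in this interval at which
\[
|X^B+M^B_t|\le Cn^{-3/2-6\eps+\eta/2}\le n^{-3/2-5\eps-2\eta}\le m_{k+1}.
\]
Since $\sigma_BX^B\ge0$, this gives $\beta^B(\langle M^B\rangle_t)\le m_{k+1}$. By \eqref{eq:QV} and the previous step, $\langle M^B\rangle_t$ belongs to $[m_{k+1}^2,m_k^2]$. Therefore $E_B$ does not occur, which proves the proposition.\qed

\end{document}
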